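\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\Mp{\mathcal{M}_p}
\newcommand\bS{\mathbf{S}}
\newcommand\One{\mathbf{1}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\opn[2]{|\!|\!|#1|\!|\!|_{#2}}
\newcommand\dist{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\begin{document}

\title[Multipliers for the Ornstein--Uhlenbeck operator]{Characterisation of $L^p$ spectral multipliers\\ for the Ornstein--Uhlenbeck operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

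\begin{abstract}
Let $\cL$ be the Ornstein--Uhlenbeck operator, let $\gamma$ be the Gauss measure on $\R^n$, and let $1<p<\infty$, $p\neq2$. We prove that the operators $m(t\cL)$, $t>0$, are uniformly bounded on $L^p(\gamma)$ if and only if $m$ extends holomorphically to the sector of half-angle $\arcsin|2/p-1|$ and the functions $\xi\mapsto m\bigl(t(\xi+i/p)(\xi-i/p')\bigr)$ form a bounded family of Fourier multipliers of $L^p(\R)$. The condition is the same in every dimension, and it shows that the critical H\"older regularity on the boundary of the sector is $\frac12|1/p-1/2|$. We also treat a single operator $m(\cL)$, where $m$ is an arbitrary bounded sequence. We show that the interior of the set of exponents for which it is bounded is determined by the analytic continuation of $\sum_j m(j)\zeta^{-j-1}$. In particular, boundedness on $L^p$ in dimension one implies bounds independent of the dimension on $L^q$ for all $q$ strictly between $p$ and $p'$.
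\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma=\gamma_n$ be the measure $\pi^{-n/2}e^{-|x|^2}\dd x$ on $\R^n$, and let $\cL=-\frac12\Delta+x\cdot\nabla$ be the Ornstein--Uhlenbeck operator. It is self-adjoint on $L^2(\gamma)$, with eigenvalues $0,1,2,\dots$ and spectral projections $\cP_j$. A basic problem of Gaussian harmonic analysis is to decide for which $m$ the operator $m(\cL)=\sum_j m(j)\cP_j$ is bounded on $L^p(\gamma)$.

Sufficient conditions go back to E.M.~Stein \cite{St} and P.A.~Meyer \cite{Me}. It was discovered in \cite{GMMST} that the relevant domain is the sector
$$
\bS_p=\{\lambda\neq0:\ |\arg\lambda|<\arcsin|2/p-1|\}.
$$
By \cite{GMMST,MMS}, it suffices that $m$ be bounded and holomorphic in $\bS_p$ and satisfy a condition of H\"ormander type of order greater than one on its boundary. A.~Carbonaro and O.~Dragi\v{c}evi\'c \cite{CD} proved a theorem of this kind for every symmetric contraction semigroup. In the opposite direction, W.~Hebisch, G.~Mauceri and S.~Meda \cite{HMM} showed that bounded holomorphy in $\bS_p$ is necessary if $m$ is a \emph{uniform} multiplier, that is, if all the operators $m(t\cL)$ obey the same bound.

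Endpoint theories have been developed too: see \cite{MM,Br} for Hardy spaces, and \cite{GM} for recent weak type estimates for Riesz transforms. Carbonaro, Mauceri and Meda \cite{CMM} compared two Gaussian Hardy spaces. They found that the shifted imaginary powers of $\cL$ map only the smaller one into $L^1(\gamma)$, because of the size of their kernels far from the diagonal. They also found that invariant operators on homogeneous trees do not distinguish between the corresponding spaces. On trees the $L^p$ multipliers have since been characterised in terms of Fourier multipliers \cite{CMW}. For $\cL$, as far as we know, no necessary and sufficient condition has been found for any $p$ in $(1,\infty)\setminus\{2\}$.

In this paper we give such a condition. Write $\Mp$ for the space of Fourier multipliers of $L^p$. Our main result, Theorem~\ref{t:main}, states that $m$ is a uniform multiplier of $L^p(\gamma_n)$ if and only if it has a bounded holomorphic extension to $\bS_p$ for which the right hand side of
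\begin{equation}\label{f:main}
\sup_{t>0}\opn{m(t\cL)}{L^p(\gamma_n)}\asymp|m(0)|+\sup_{t>0}\bigl\|\xi\mapsto m\bigl(t(\xi+i/p)(\xi-i/p')\bigr)\bigr\|_{\Mp(\R)}
\end{equation}
is finite, and that then \eqref{f:main} holds. The curves on the right are the parabolas inscribed in $\bS_p$. Two consequences are worth noting. The class of uniform multipliers does not depend on $n$, in contrast with the class of radial Fourier multipliers. Moreover, H\"older continuity of any order greater than $\frac12|1/p-1/2|$ up to the boundary suffices, and no smaller order does (Corollary~\ref{c:holder}).

The difficulty in \eqref{f:main} is that no smoothness may be lost, so the kernel of $m(\cL)$ cannot be estimated in absolute value. Near a point at distance $R$ from the origin, $\cL$ resembles a Laplacian with constant drift, whose symbol describes one of the parabolas. At the critical angle, and after conjugation by a quadratic phase, this approximation is good for times up to $R^{-2/3}$. That is much longer than the time $R^{-2}$ associated with the admissible balls of \cite{MM,CMM}. At exactly the same time the Mehler kernel begins to decay, because the region where the semigroup is contractive bends away from its tangent to third order. The two regimes therefore match.

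Without uniformity, $m$ is just a sequence, and it need not be related to a holomorphic function in $\bS_p$: take $m(j)=(-1)^j$. In Section~\ref{s:arb} we show that the role of the sector is then played by the lens $E_p$ of those $z$ for which $z^{\cL}$ is a contraction of $L^p(\gamma)$ \cite{W,E}. Set
$$
\widehat m(\zeta)=\sum_{j\ge0}m(j)\,\zeta^{-j-1}.
$$
If $m(\cL)$ is bounded on $L^p(\gamma_1)$, then $\widehat m$ continues to $\C\setminus E_p$ and is $O(1/\dist(\zeta,E_p))$ there. Conversely, this property implies boundedness on $L^q(\gamma_n)$, uniformly in $n$, for all $q$ strictly between $p$ and $p'$. For arbitrary sequences this leaves undecided only the endpoints of the interval of boundedness.

Several ingredients come from earlier work. The form of the Mehler kernel that we use is from \cite{GMMST}. The holomorphic extension in Theorem~\ref{t:main} is the theorem of \cite{HMM}, and the rescaling that proves the necessity of our condition is in the spirit of that paper. The main new point is sufficiency. Section~\ref{s:arb} rests on P\'olya's theory of the Borel transform \cite[Ch.~5]{Bo} and on \cite{W,E,CD}.

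The letters $C$ and $c$ stand for positive constants, not necessarily the same at each occurrence. In Sections~\ref{s:not}--\ref{s:unif} they may depend on $p$, on $n$ and on fixed cutoff functions, but not on the multiplier.

\section{Notation and preliminary results}\label{s:not}

Since $m(\cL)$ is its own transpose, it suffices to consider $1<p<2$, and we do so from now on. Put
$$
\theta=\theta_p=\arccos(2/p-1),\qquad\phi=\pi/2-\theta .
$$
Then $\bS=\bS_p$ is the set where $\Re(e^{i\theta}\lambda)>0$ and $\Re(e^{-i\theta}\lambda)>0$. We write $\opn{\cdot}{p}$ for operator norms on $L^p$. For $w\in\C^n$, $w^2$ means $\sum w_k^2$.

\begin{definition}
\emph{A bounded function $m$ on $[0,\infty)$, continuous on $(0,\infty)$, is a \emph{uniform multiplier} of $L^p(\gamma)$ if $\sup_{t>0}\opn{m(t\cL)}{p}<\infty$.}
\end{definition}

The operator with kernel $\kappa(y-x)$ has symbol $\int\kappa(v)e^{iv\cdot\xi}\dd v$. We shall often use the affine invariance of the $\Mp$ norm and the estimate
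\begin{equation}\label{f:wiener}
\|\widehat a\|_1\le C\,\|a\|_2^{1/2}\,\|a'\|_2^{1/2}
\end{equation}
for functions on $\R$. Define
$$
E_p=\{z\in\C:\ |z-i\cot\theta|\le1/\sin\theta,\ \ |z+i\cot\theta|\le1/\sin\theta\}.
$$
Apart from its corners $\pm1$, this is the set where $|\arg((1-z)/(1+z))|\le\theta$. We need two known results.
\begin{enumerate}
\item[(A)] If $z\in E_p$, then $z^{\cL}$ is a contraction of $L^p(\gamma_n)$ for every $n$ \cite{W,E}.
\item[(B)] If $m$ is bounded and holomorphic in $\{|\arg\lambda|<\phi'\}$, with $\phi'>\phi$, then $\opn{m(\cL)}{p}\le C_{p,\phi'}(|m(0)|+\sup|m|)$, independently of $n$ \cite{CD}.
\end{enumerate}

The map $Uf=\pi^{-n/2p}e^{-|x|^2/p}f$ is an isometry of $L^p(\gamma)$ onto $L^p(\R^n)$. For $r>0$ let $K_r$ be the kernel of $U\exp(-2e^{i\theta}r\cL)U^{-1}$. Put $u=x+y$, $v=y-x$ and $s=\tanh(e^{i\theta}r)$. Mehler's formula gives
\begin{equation}\label{f:mehler}
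K_r(x,y)=\frac{(1+s)^n}{(4\pi s)^{n/2}}\,e^{E},\qquad E=-\frac{s|u|^2}4-\frac{|v|^2}{4s}+\frac{\cos\theta}2\,u\cdot v .
\end{equation}
With $\varsigma=e^{-i\theta}s=r-e^{2i\theta}r^3/3+O(r^5)$, completing the square yields
\begin{equation}\label{f:square}
E=-e^{-i\theta}\,\frac{(v-\varsigma u)^2}{4\varsigma}+\frac i2\sin\theta\;u\cdot(v-\varsigma u).
\end{equation}

\begin{lemma}\label{l:mehler}
For all sufficiently small $r$,
$$
\Re E\le-c\,|v-ru|^2/r-c\,r^3|u|^2,\qquad r\,|\partial_rK_r|\le C\bigl(1+r|u|^2+|v|^2/r\bigr)|K_r| .
$$
\end{lemma}

\begin{proof}
Write $v-\varsigma u=(v-ru)+(r-\varsigma)u$. The first term in \eqref{f:square} has real part at most $-c|v-ru|^2/r+Cr^5|u|^2$. The second has real part $(-\frac16\sin\theta\sin2\theta\,r^3+O(r^5))|u|^2$. The bound for the derivative is clear from \eqref{f:mehler}.
\end{proof}

\section{Multipliers on parabolas}\label{s:par}

Given $x_0\in\R^n\setminus\{0\}$, put $R=|x_0|$, $\eta=\xi+\sin\theta\,x_0$ and $\rho(\eta)=2R^2\sin\theta-2x_0\cdot\eta$. Define
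\begin{equation}\label{f:Lambda}
\Lambda_{x_0}(\xi)=(\xi-i\cos\theta\,x_0)^2+R^2=e^{i\phi}\rho(\eta)+|\eta|^2 .
\end{equation}
Then
\begin{equation}\label{f:touch}
\Re\bigl(e^{\pm i\theta}\Lambda_{x_0}(\xi)\bigr)=\cos\theta\,|\xi\pm\sin\theta\,x_0|^2,\qquad|\Lambda_{x_0}(\xi)|\asymp R^2+|\xi|^2 .
\end{equation}
So $\Lambda_{x_0}$ takes values in $\bS$, except at two points. The kernel of $\exp(-e^{i\theta}r\Lambda_{x_0}(D))$ is
\begin{equation}\label{f:frozen}
(4\pi e^{i\theta}r)^{-n/2}\exp\bigl(-e^{-i\theta}|\nu|^2/4r+i\sin\theta\,x_0\cdot\nu\bigr),\qquad\nu=v-2rx_0 .
\end{equation}
In dimension one, $\Lambda_R(-2R\xi)=4R^2(\xi+i/p)(\xi-i/p')$.

Throughout this section $m$ is bounded and holomorphic in $\bS$, $G_R=m\circ\Lambda_R$, and
$$
A=A(m):=\sup_{R>0}\|G_R\|_{\Mp(\R)}<\infty .
$$
This is the last term of \eqref{f:main}. The parabolas $\Lambda_R(\R)$ cover $\bS$, so $|m|\le A$.

\begin{lemma}\label{l:strip}
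The function $G_R$ is holomorphic in the strip $\Sigma_R=\{0<\Im\xi<2R\cos\theta\}$. On each horizontal line of the closed strip it has $\Mp$ norm at most $A$. If $\delta>0$ and $m_\delta(\lambda)=m(\lambda+\delta)e^{-\delta\lambda}$, then $A(m_\delta)\le A$.
\end{lemma}

\begin{proof}
The strip is mapped to the interior of the parabola, and $G_R(2iR\cos\theta-\xi)=G_R(\xi)$. The second assertion therefore follows from the Poisson formula for the strip. If $R'^2=R^2+\delta$, then $m(\Lambda_R(\xi)+\delta)=G_{R'}(\xi+i(R'-R)\cos\theta)$. Finally, $e^{-\delta\Lambda_R}$ is the symbol of a positive kernel of mass at most $1$.
\end{proof}

In the rest of the section we assume that $m$ is \emph{regular}, meaning that it is holomorphic near $\overline\bS$ and decays exponentially there. Each $m_\delta$ is regular. All bounds will depend on $m$ only through $A$.

Take $n=1$ and $x_0=R$. The equation $\Lambda_R(\xi+d)=\Lambda_R(\xi)+w$ reads $d^2+2d(\eta-e^{i\phi}R)=w$. For $|\eta|\le c_0R$ and $0<w\le c_0R^2$, with $c_0$ small, it has the solution
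$$
d=(w/R)\,F_0(\eta/R,\,w/R^2),
$$
where $F_0$ is holomorphic near the origin and $F_0(0,0)=-e^{-i\phi}/2$. Thus $\Im d\asymp|d|\asymp w/R$, and we may assume that $|d|\le R\cos\theta$. Cauchy's formula gives
\begin{equation}\label{f:cauchy}
m(\Lambda_R(\xi)+w)=\frac1{2\pi i}\int_{\partial\Sigma_R}G_R(\xi+\sigma)\,\frac{2d}{\sigma^2-d^2}\dd\sigma ,
\end{equation}
and $|\sigma\pm d|\asymp|\sigma|+|d|$ on $\partial\Sigma_R$.

Fix a smooth function $\psi$ supported in $[1/2,2]$ such that $\sum_\tau\psi(r/\tau)=1$ for $r>0$. In sums, $\tau$ always ranges over integer powers of $2$.

\begin{lemma}\label{l:window}
The following hold:
\begin{enumerate}
\item[(i)] there is $C_1$ such that, if $\tau R^2\ge C_1$ and $\chi$ is smooth and supported in $[-1/2,1/2]$, then
$$
\bigl\|\eta\mapsto\chi(\sqrt\tau\,\eta)\,m\bigl(e^{i\phi}(2R^2\sin\theta-2R\eta)+1/\tau\bigr)\bigr\|_{\Mp(\R)}\le CA\|\chi\|_{C^1};
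$$
\item[(ii)] if $\chi$ is a smooth function on $\R^n$ supported in $\{|\eta|\le c_0\}$, then $\chi(\eta/R)\,m(\Lambda_{x_0}(\xi))$ has $\Mp(\R^n)$ norm at most $CA$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) the argument of $m$ is $\Lambda_R(\xi)+w$, where $w=1/\tau-\eta^2\asymp1/\tau$. For large $C_1$ we may apply \eqref{f:cauchy}. Put $\ell=1/(\tau R)$. As a function of $\sqrt\tau\,\eta$, the derivative of $d$ is $O(\ell)$. By \eqref{f:wiener}, the $\Mp$ norm of $\chi(\sqrt\tau\,\eta)\,2d/(\sigma^2-d^2)$ is at most $C\|\chi\|_{C^1}\ell/(\ell^2+|\sigma|^2)$. Integrating in $\sigma$ proves (i).

In (ii) we may assume that $n\ge2$ and $x_0=(R,0,\dots,0)$. Write $\xi=(\xi_1,\xi')$, so that $\Lambda_{x_0}(\xi)=\Lambda_R(\xi_1)+|\xi'|^2$. We use \eqref{f:cauchy} with $w=|\xi'|^2$. For $2^j\le2R$ put $\ell_j=4^j/R$ and
$$
q_{j,\sigma}(\xi)=\chi(\eta/R)\,\psi(2^{-j}|\xi'|)\,\frac{2d}{\sigma^2-d^2}.
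$$
This is $\ell_j/(\ell_j^2+|\sigma|^2)$ times a function of $(\eta_1/R,2^{-j}\xi')$ that ranges in a bounded subset of $C_c^\infty$. Hence the upper side of $\partial\Sigma_R$ contributes at most $CA\sum_j\ell_j/R\le CA$ to the norm.

On the real axis we replace $\sigma$ by $\ell_j\sigma$ in the $j$th term, and put $p_j=\ell_jq_{j,\ell_j\sigma}$. The operators $G_R(D_1+\ell_j\sigma)$ are conjugates of the single operator $G_R(D_1)$ by unimodular functions. By Littlewood--Paley theory in $x'$ and the Marcinkiewicz--Zygmund theorem,
$$
\Bigl\|\sum_jG_R(D_1+\ell_j\sigma)\,p_j(D)f\Bigr\|_p\le CA\,\Bigl\|\Bigl(\sum_j|p_j(D)f|^2\Bigr)^{1/2}\Bigr\|_p\le\frac{CA}{1+\sigma^2}\,\|f\|_p .
$$
The last step follows from Khintchine's inequality and the Marcinkiewicz multiplier theorem. It remains to integrate in $\sigma$.
\end{proof}

Next we decompose $m$ along the two critical rays in the time variable. Put
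$$
k^\pm(r)=\frac1{2\pi}\int_0^\infty m(e^{\pm i\phi}\rho)\,e^{\pm ir\rho}\dd\rho,\qquad m_\tau^\pm(\lambda)=\int_0^\infty k^\pm(r)\,\psi(r/\tau)\exp(-e^{\pm i\theta}r\lambda)\dd r .
$$
By Cauchy's formula on $\partial\bS$, we have $m=\sum_\tau(m_\tau^++m_\tau^-)$ in $\bS$. If $a$ is smooth and supported in $[\tau/2,2\tau]$, then \eqref{f:wiener} gives
\begin{equation}\label{f:crude}
\Bigl|\int k^\pm(r)\,a(r)\dd r\Bigr|\le CA\,\sup\bigl(|a|+\tau|a'|\bigr).
\end{equation}
The function $\lambda\mapsto\overline{m(\bar\lambda)}$ satisfies the same hypotheses as $m$, and passing to it exchanges the two signs, up to complex conjugation. So estimates proved for the sign $+$ have counterparts for the sign $-$.

Given a dyadic number $\tau_0$, set
$$
m^0=\sum_{\tau\le\tau_0}(m_\tau^++m_\tau^-),\qquad m^\pm=\sum_{\tau>\tau_0}m_\tau^\pm .
$$

\begin{lemma}\label{l:split}
The function $m^0(|\xi|^2)$ has $\Mp(\R^n)$ norm at most $CA$. If $1/2<\tau_0R^2\le1$, so does $m^+(\Lambda_{x_0}(\xi))$.
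\end{lemma}

\begin{proof}
By \eqref{f:crude}, $|m^\pm_\tau(\lambda)|\le CA(1+\tau|\lambda|)\exp(-\tau\Re(e^{\pm i\theta}\lambda)/2)$ when $\Re(e^{\pm i\theta}\lambda)\ge0$. Hence $m^\pm=O(A)$ on every set of the form
\begin{equation}\label{f:region}
\{\lambda:\ \tau_0|\lambda|\ge c,\ \ \Re(e^{\pm i\theta}\lambda)\ge c|\lambda|\}.
\end{equation}
Therefore $m^0=m-m^+-m^-$ is $O(A)$ for $|\arg\lambda|\le\phi/2$ and $\tau_0|\lambda|\ge1$. On a disc $\tau_0|\lambda|\le B$, estimate \eqref{f:crude} gives $|m_\tau^\pm(\lambda)-m_\tau^\pm(1/\tau_0)|\le C_BA\tau/\tau_0$ for $\tau\le\tau_0$. So $m^0=O(A)$ on such discs too. The first assertion follows from Mihlin's theorem.

Let $\chi=\chi(\eta/R)$ be as in Lemma~\ref{l:window}~(ii), with small support and equal to $1$ near $\eta=0$. By \eqref{f:touch}, \eqref{f:region} and Cauchy's estimates, $(1-\chi)\,m^+(\Lambda_{x_0})$ and $\chi\,m^-(\Lambda_{x_0})$ satisfy Mihlin's condition with constant $CA$. So does $\chi\,m^0(\Lambda_{x_0})$, by the bound on discs. Since $\chi m^+=\chi(m-m^0-m^-)$, Lemma~\ref{l:window}~(ii) completes the proof.
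\end{proof}

The last result of this section allows us to replace the Gaussian in \eqref{f:frozen} by any smooth profile. An \emph{amplitude} is a Schwartz function $\Psi$ on $\R\times\R^n$ supported in $[1/2,2]\times\R^n$. Let $C_\Psi$ be the convolution operator with kernel
$$
\tau^{-n/2}\int k^+(r)\,e^{i\sin\theta\,x_0\cdot\nu}\,\Psi\Bigl(\frac r\tau,\frac\nu{\sqrt\tau}\Bigr)\dd r,\qquad\nu=v-2rx_0 .
$$
By \eqref{f:frozen}, $m_\tau^+(\Lambda_{x_0}(D))=C_{\Psi_0}$, where
$$
\Psi_0(\tilde r,\tilde\nu)=\psi(\tilde r)\,(4\pi e^{i\theta}\tilde r)^{-n/2}\exp(-e^{-i\theta}|\tilde\nu|^2/4\tilde r).
$$

\begin{proposition}\label{p:packet}
There is a Schwartz seminorm $\|\cdot\|_*$ such that $\opn{C_\Psi}{p}\le A\|\Psi\|_*$ whenever $\tau R^2\ge1$.
\end{proposition}

\begin{proof}
Assume that $x_0=(R,0,\dots,0)$, and put $h=R\sqrt\tau\ge1$. Let $\beta$ be a smooth function that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Put $b(\rho)=\beta(\tau\rho)\,m(e^{i\phi}\rho+1/\tau)$. Then $|b|\le CA$ and $|b'|\le CA\tau$. Translating the ray of integration in the definition of $k^+$ by $1/\tau$, we find that
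$$
k^+(r)=\frac{\exp(e^{i\theta}r/\tau)}{2\pi}\int b(\rho)\,e^{ir\rho}\dd\rho+O(A/\tau)\qquad(0<r\le2\tau).
$$
The error term gives a kernel of $L^1$ norm at most $CA\sup_{\tilde r}\|\Psi(\tilde r,\cdot)\|_1$. Since $2x_0\cdot\xi=-\rho(\eta)$, the main term has symbol
$$
\frac1{2\pi}\int b\bigl(\rho(\eta)+\sigma/\tau\bigr)\,\Phi(\sigma,\tilde\eta)\dd\sigma,\qquad\tilde\eta=\sqrt\tau\,\eta,
$$
where $\Phi(\sigma,\tilde\eta)=\iint\exp(e^{i\theta}\tilde r+i\tilde r\sigma+i\tilde\nu\cdot\tilde\eta)\,\Psi(\tilde r,\tilde\nu)\dd\tilde r\dd\tilde\nu$ is a Schwartz function.

Take a smooth partition of unity $\{\chi(\tilde\eta_1-j)\}_{j\in\mathbb Z/4}$ with $\chi$ supported in $[-1/4,1/4]$. After a slightly larger cutoff in $\tilde\eta_1-j$, the function $\Phi(\sigma,\cdot)$ has $\Mp$ norm at most $(1+|\sigma|+|j|)^{-4}$ times a fixed seminorm of $\Psi$. So it suffices to prove that
\begin{equation}\label{f:piece}
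\bigl\|\chi(\tilde\eta_1-j)\,b\bigl(\rho_j-2R\tau^{-1/2}(\tilde\eta_1-j)\bigr)\bigr\|_{\Mp(\R)}\le CA\,(1+|\sigma|+|j|),
\end{equation}
where $\rho_j=2R^2\sin\theta+(\sigma-2hj)/\tau$.

By \eqref{f:wiener} the left hand side is at most $CAh$. This is enough unless $h$ is large and $|\sigma|+|j|\le ch$, with $c$ as small as we please. In that case $\rho_j=2R_j^2\sin\theta$ with $R/2\le R_j\le2R$, and the factor $\beta$ equals $1$ on the support. Then \eqref{f:piece} follows from Lemma~\ref{l:window}~(i), with $R_j$ in place of $R$.
\end{proof}

\section{Uniform multipliers of the Ornstein--Uhlenbeck operator}\label{s:unif}

Let $m$ be regular. Denote by $T_\tau^\pm$ the operator $Um_\tau^\pm(2\cL)U^{-1}$. The kernel of $T_\tau^+$ is
$$
\int k^+(r)\,\psi(r/\tau)\,K_r(x,y)\dd r .
$$
Fix a small dyadic number $\tau_*$, depending only on $p$ and $n$, and put $R_*=\tau_*^{-1/2}$. The following lemma compares $T_\tau^+$ with its Euclidean model.

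\begin{lemma}\label{l:freeze}
Suppose that $R=|x_0|\ge R_*$ and $R^{-2}\le\tau\le\tau_*$. Put
$$
Q=B(x_0,R^{1/3}),\qquad\epsilon=\sqrt\tau\,R^{1/3},\qquad W(x)=\exp\bigl(-\tfrac i2\sin\theta\,|x-x_0|^2\bigr).
$$
The following hold:
\begin{enumerate}
\item[(i)] $\opn{\One_QT_\tau^+}{p}\le CA\exp(-c\,\epsilon^6)$;
\item[(ii)] if $\epsilon\le1$, then $\opn{\One_Q\bigl(T_\tau^+-\overline W\,m_\tau^+(\Lambda_{x_0}(D))\,W\bigr)}{p}\le CA\,\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in2Q$ and $r\in[\tau/2,2\tau]$. Put $\nu=v-2rx_0$ and $g=u-2x_0$. Then $v-ru=\nu-rg$, and
$$
u\cdot(v-ru)=2x_0\cdot\nu-v\cdot g+2g\cdot\nu-r|g|^2,\qquad v\cdot g=|y-x_0|^2-|x-x_0|^2 .
$$
By \eqref{f:square},
$$
K_r(x,y)=\overline{W(x)}\,W(y)\,e^{i\sin\theta\,x_0\cdot\nu}\,\frac{(1+s)^n}{(4\pi s)^{n/2}}\,e^{\widetilde E},
$$
where
$$
\widetilde E=-e^{-i\theta}\frac{(\nu-rg+(r-\varsigma)u)^2}{4\varsigma}+\frac i2\sin\theta\,\bigl[2g\cdot\nu-r|g|^2+(r-\varsigma)|u|^2\bigr].
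$$

Introduce the variables $\tilde r=r/\tau$, $\tilde\nu=\nu/\sqrt\tau$ and $X=R^{-1/3}(x-x_0)$. Since $g=2(x-x_0)+2rx_0+\nu$,
\begin{equation}\label{f:scaled}
\sqrt\tau\,g=2\epsilon X+2\tilde r\epsilon^3\frac{x_0}R+\tau\tilde\nu,\qquad\tau^{3/2}u=2\epsilon^3\frac{x_0}R+\tau\sqrt\tau\,g .
\end{equation}
Note that $\tau\le\epsilon^2$, and that $(r-\varsigma)/r^3$ is analytic near $0$. It follows that
$$
\widetilde E=-e^{-i\theta}|\tilde\nu|^2/4\tilde r+\mathcal E,
$$
where $\mathcal E$ is a polynomial of degree two in $\tilde\nu$. Its coefficients are smooth functions of $(\tilde r,X)$, and each of their derivatives, of order zero included, is $O(\epsilon+\epsilon^6)$.

We claim that
\begin{equation}\label{f:decay}
\Re\widetilde E\le C-c|\tilde\nu|^2-c\,\epsilon^6 .
\end{equation}
Put $Y=|v-ru|^2/\tau+\tau^3|u|^2$. Lemma~\ref{l:mehler} gives $\Re\widetilde E=\Re E\le-cY$. Since $2x=(1-r)u-(v-ru)$ and $|x|\ge R/2$, we have $\epsilon^6=\tau^3R^2\le CY$. Since $\nu=(v-ru)+rg$ and $\tau$ is small, \eqref{f:scaled} gives $|\tilde\nu|\le C(\sqrt Y+1+\epsilon^3)$. The claim follows.

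Let $\chi$ be smooth, supported in $|X|<2$ and equal to $1$ for $|X|\le1$. Put
$$
\Psi(\tilde r,\tilde\nu,X)=\chi(X)\,\psi(\tilde r)\,\tau^{n/2}\frac{(1+s)^n}{(4\pi s)^{n/2}}\,e^{\widetilde E}.
$$
By \eqref{f:decay} and the description of $\mathcal E$, every Schwartz seminorm of $\Psi$ is $O(\exp(-c\epsilon^6))$. If $\epsilon\le1$, every Schwartz seminorm of $\Psi-\chi(X)\Psi_0$ is $O(\epsilon)$.

Write $\Psi=\int e^{iX\cdot\omega}\Psi_\omega\dd\omega$. Then
$$
\One_QT_\tau^+=\One_Q\overline W\int e^{iX\cdot\omega}\,C_{\Psi_\omega}\dd\omega\;W,
$$
and $\int\|\Psi_\omega\|_*\dd\omega\le C\exp(-c\epsilon^6)$. So (i) follows from Proposition~\ref{p:packet}. The same argument, applied to $\Psi-\chi\Psi_0$, proves (ii).
\end{proof}

\begin{theorem}\label{t:main}
Let $n\ge1$ and $p\in(1,\infty)\setminus\{2\}$. Let $m$ be bounded on $[0,\infty)$ and continuous on $(0,\infty)$. The following are equivalent:
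\begin{enumerate}
\item[(i)] $m$ is a uniform multiplier of $L^p(\gamma_n)$;
\item[(ii)] the restriction of $m$ to $(0,\infty)$ has a bounded holomorphic extension to $\bS_p$, and the functions $\xi\mapsto m\bigl(t(\xi+i/p)(\xi-i/p')\bigr)$, $t>0$, form a bounded subset of $\Mp(\R)$.
\end{enumerate}
When they hold, \eqref{f:main} is valid with constants that depend only on $p$ and $n$.
\end{theorem}

\begin{proof}
Condition (ii) is the same for $p$ and $p'$, so we may keep the assumption $p<2$.

We first prove that (ii) implies (i). Since $A(m)$ is invariant under dilations, it suffices to show that
$$
\opn{m(2\cL)(I-\cP_0)}{p}\le CA .
$$
We have $m_\delta(2j)\to m(2j)$ for $j\ge1$ as $\delta\to0$, and polynomials are dense. So by Lemma~\ref{l:strip} we may assume that $m$ is regular.

\emph{Step 1: large times.} The points $z(r)=\exp(-2e^{\pm i\theta}r)$ lie in the interior of $E_p$, because
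$$
\frac{|\Im s|}{\Re s}=\frac{|\sin(2r\sin\theta)|}{\sinh(2r\cos\theta)}<\tan\theta .
$$
They tend to $0$ exponentially. By (A), $z\mapsto z^\cL$ is bounded and holomorphic in the interior of $E_p$. Hence $z(r)^\cL-\cP_0$ and its derivative in $r$ have norm at most $Ce^{-cr}$ for $r\ge\tau_*$. Applying \eqref{f:crude} to matrix coefficients gives
$$
\sum_{\tau>\tau_*}\opn{m_\tau^\pm(2\cL)(I-\cP_0)}{p}\le CA .
$$
It remains to bound $\sum_{\tau\le\tau_*}T_\tau$ on $L^p(\R^n)$, where $T_\tau=T_\tau^++T_\tau^-$.

\emph{Step 2: localisation.} Cover $\{|x|\ge R_*\}$ by balls $Q=B(x_0,R^{1/3})$, with $R=|x_0|\ge R_*$, such that the balls $\frac14Q$ are disjoint. Add the ball $Q_0=B(0,R_*)$, for which we set $R=R_*$. Choose disjoint sets $Q'\subset Q$ that cover $\R^n$.

For $\tau\le\tau_*$ put $L_\tau=100\max(1,\tau R^{2/3})$. As $\tau_*$ is small, the radius of $L_\tau Q$ is at most $R/2$ when $Q\ne Q_0$. Dilates $LQ$ with this property have overlap at most $CL^n$.

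If $x\in Q$ and $y\notin L_\tau Q$, then $|v|\ge99\max(1,\tau R)$. Hence, for $r\le2\tau$,
$$
|v-ru|=|(1-r)v-2rx|\ge|v|/2 .
$$
By Lemma~\ref{l:mehler} and \eqref{f:crude}, the kernel of $T_\tau$ at $(x,y)$ is at most $CA\tau^{-n/2}e^{-c|v|^2/\tau}$ in modulus. Summing over $\tau$ gives $CAe^{-c|v|^2}$, which is integrable in $v$. So it suffices to bound
$$
\sum_Q\sum_{\tau\le\tau_*}\One_{Q'}T_\tau\One_{L_\tau Q}.
$$

Consider the terms with $\tau R^{2/3}\in(2^l,2^{l+1}]$, for a fixed $l\ge0$. There is at most one for each $Q$, and none for $Q_0$. By Lemma~\ref{l:freeze}~(i) and the overlap bound, their sum has norm at most $CA\,2^{ln/p}\exp(-c8^l)$. This is summable in $l$.

For a given $Q$, let $\tau_0$ be the largest dyadic number not exceeding $R^{-2}$, and let $\tau_1$ be the largest one not exceeding $\min(\tau_*,R^{-2/3})$. The balls $100Q$ have bounded overlap. So we only need to prove that
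\begin{equation}\label{f:goal}
\opn{\One_Q\textstyle\sum_{\tau\le\tau_1}T_\tau\One_{100Q}}{p}\le CA .
\end{equation}

\emph{Step 3: the times $\tau\le\tau_0$.} Let $H_r(v)=(4\pi e^{i\theta}r)^{-n/2}\exp(-e^{-i\theta}|v|^2/4r)$, the kernel of $\exp(e^{i\theta}r\Delta)$. If $x\in Q$ and $r\le2\tau_0$, then \eqref{f:mehler} shows that $K_r=H_re^{\mathcal F}$, with
$$
|\mathcal F|+r|\partial_r\mathcal F|\le C\bigl(r+rR^2+R|v|+|v|^2\bigr).
$$
As $r$ is small and $rR^2\le2$, it follows that
$$
|K_r-H_r|+r|\partial_r(K_r-H_r)|\le CR\sqrt r\;r^{-n/2}e^{-c|v|^2/r}.
$$
By \eqref{f:crude}, $\One_Q(\sum_{\tau\le\tau_0}T_\tau-m^0(-\Delta))$ has norm at most $CA\sum_{\tau\le\tau_0}R\sqrt\tau\le CA$. By Lemma~\ref{l:split}, $\opn{m^0(-\Delta)}{p}\le CA$. This proves \eqref{f:goal} for $Q_0$, where $\tau_0=\tau_1$.

\emph{Step 4: the times $\tau_0<\tau\le\tau_1$.} It suffices to treat the sign $+$. The numbers $\epsilon=\sqrt\tau R^{1/3}$ have bounded sum over this range. By Lemma~\ref{l:freeze}~(ii), we may therefore replace $\sum T_\tau^+$ by the conjugate under $W$ of
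$$
m^+(\Lambda_{x_0}(D))-\sum_{\tau>\tau_1}m_\tau^+(\Lambda_{x_0}(D)).
$$
The first operator has norm at most $CA$, by Lemma~\ref{l:split}. There are boundedly many $\tau$ with $\tau_1<\tau\le400R^{-2/3}$, and Proposition~\ref{p:packet} applies to each of them.

Suppose that $\tau>400R^{-2/3}$, $x\in Q$ and $y\in100Q$. Then $|v|\le\tau R/2$, so that $|\nu|\ge\tau R/2$ in \eqref{f:frozen}. By \eqref{f:crude}, the restriction of the kernel of $m_\tau^+(\Lambda_{x_0}(D))$ to these $v$ has $L^1$ norm at most $CAe^{-c\tau R^2}$. This is summable in $\tau$. Thus \eqref{f:goal} holds, and (i) is proved.

\medskip
Now assume (i), and let $B=\sup_t\opn{m(t\cL)}{p}$. Clearly $|m(0)|\le B$. By considering functions of one variable we may take $n=1$. With $H=\frac12(-\partial^2+x^2-1)$, we have
$$
Um(t\cL)U^{-1}=e^{-x^2\cos\theta/2}\,m(tH)\,e^{x^2\cos\theta/2}.
$$
Fix $R>0$, and substitute $x=N+Ry/N$ and $t=2R^2/N^2$. Then $tH$ becomes
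$$
H_N=-\partial_y^2+R^2(1+Ry/N^2)^2-R^2/N^2 .
$$
As $N\to\infty$, $H_N$ tends to $-\partial_y^2+R^2$ on $C_c^\infty(\R)$, hence in the strong resolvent sense. The spectrum of the limit avoids $0$, the only possible discontinuity of $m$. So $m(H_N)\to m(-\partial_y^2+R^2)$ strongly on $L^2(\R)$ \cite[Thms VIII.20 and VIII.25]{RS}.

Put $a=R\cos\theta$. Locally uniformly in $y$, we have $(x^2-N^2)\cos\theta/2\to ay$. Testing against functions in $C_c^\infty(\R)$, we conclude that $e^{-ay}m(-\partial_y^2+R^2)e^{ay}$ has norm at most $B$ on $L^p(\R)$.

Let $\kappa$ be the convolution kernel of $m(-\partial_y^2+R^2)$, which is even. We have shown that the Fourier transforms of $e^{\pm av}\kappa$ have $\Mp$ norm at most $B$; in particular they are bounded by $B$. By the Paley--Wiener and three lines theorems, $m(\xi^2+R^2)$ extends to an even holomorphic function in $|\Im\xi|<a$, bounded by $B$, with these boundary values. Thus $m|_{(R^2,\infty)}$ extends holomorphically to the interior of the parabola $\Lambda_R(\R)$.

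These interiors are convex, each contains a half-line of $\R_+$, and their union is $\bS$. So the extensions fit together, and $A(m)\le B$.
\end{proof}

For $0<\alpha<1$, let $\mathcal H^\alpha$ be the Banach space of bounded holomorphic functions in $\bS_p$ such that
$$
|m'(\lambda)|\le C\,|\lambda|^{-\alpha}\dist(\lambda,\partial\bS_p)^{\alpha-1}.
$$
This is the dilation invariant H\"older condition of order $\alpha$ up to the boundary.

\begin{corollary}\label{c:holder}
If $\alpha>\frac12|1/p-1/2|$, then every function in $\mathcal H^\alpha$ is a uniform multiplier of $L^p(\gamma_n)$. If $\alpha<\frac12|1/p-1/2|$, this is false.
\end{corollary}

\begin{proof}
Put $\Lambda=\Lambda_1$. For the first assertion we may assume that $\alpha<1/2$. By dilation invariance, symmetry and Mihlin's theorem, it suffices to estimate $\chi\,m(\Lambda)$, where $\chi$ is a cutoff near $\eta=0$. Up to the smooth term $\chi\,m(\Lambda+1)$, this is the sum over $j\ge0$ of
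$$
g_j=\chi\,\bigl[m(\Lambda+2^{-j-1})-m(\Lambda+2^{-j})\bigr].
$$
By \eqref{f:Lambda},
$$
|g_j|\le C2^{-j}(2^{-j}+\eta^2)^{\alpha-1},\qquad|g_j'|\le C2^{-j}(2^{-j}+\eta^2)^{\alpha-2}.
$$
So $\|g_j\|_\infty\le C2^{-j\alpha}$, and $\|\widehat g_j\|_1\le C2^{j/4-j\alpha}$ by \eqref{f:wiener}. Interpolation gives $\|g_j\|_{\Mp}\le C2^{j(1/p-1/2)/2-j\alpha}$, which is summable.

For the second assertion let $P(z)=\sum_{l=N}^{2N-1}\pm z^l$ be a Rudin--Shapiro polynomial, so that $|P|\le C\sqrt N$ on the unit disc. Let $B$ be a large constant, and put
$$
m_N(\lambda)=(1+\lambda)^{-1}P\bigl(\exp(-e^{i\theta}BN\lambda)\bigr).
$$
By Bernstein's inequality, $m_N$ has norm $O(N^{1/2+2\alpha})$ in $\mathcal H^\alpha$.

Apply $m_N(\Lambda(D))$ to the function with Fourier transform $(1+\Lambda)e^{-N^2\eta^2}$, whose $L^p$ norm is $O(N^{1/p-1})$. The result is a sum of $N$ complex Gaussians, of height comparable to $1/(\sqrt BN)$ and width comparable to $\sqrt BN$, with centres $2BN$ apart. For large $B$ its norm is at least $cN^{2/p-1}$. Hence $A(m_N)\ge cN^{1/p}$. If every function in $\mathcal H^\alpha$ were a uniform multiplier, Theorem~\ref{t:main} and the closed graph theorem would give $1/p\le1/2+2\alpha$.
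\end{proof}

\section{Arbitrary multipliers}\label{s:arb}

In this section $m$ is any bounded sequence. The series $\widehat m(\zeta)$ converges for $|\zeta|>1$. If $\widehat m$ extends holomorphically to $\C\setminus E_p$, we put
$$
[m]_p=\sup_{\zeta\notin E_p}\dist(\zeta,E_p)\,|\widehat m(\zeta)| .
$$
Otherwise we put $[m]_p=\infty$.

\subsection{The interval of boundedness}

Let $h(w)=\max_{z\in E_p}\Re(zw)$. From the definition of $E_p$,
\begin{equation}\label{f:support}
h(e^{i\omega})=\begin{cases}|\cos\omega|&\text{if }|\sin\omega|\le\cos\theta,\\ (1-\cos\theta\,|\sin\omega|)/\sin\theta&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{l:borel}
If $m(\cL)$ has norm $B$ on $L^p(\gamma_1)$, then the entire function $F(w)=\sum_jm(j)w^j/j!$ satisfies $|F(w)|\le Be^{h(w)}$.
\end{lemma}

\begin{proof}
Let $e_a(x)=e^{2ax-a^2}$, $a\in\C$, be the generating function of the Hermite polynomials. Then
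$$
\int m(\cL)e_a\;e_b\dd\gamma_1=F(2ab).
$$
Write $k=\cos\theta$, $\alpha=\arg a$ and $\beta=\arg b$. A direct computation gives
$$
\log\|e_a\|_p=\frac p2\,|a|^2(1-k\cos2\alpha),\qquad\log\|e_b\|_{p'}=\frac{p'}2\,|b|^2(1+k\cos2\beta).
$$
We minimise the sum of these under the constraint $2ab=w$. Put $\omega=\alpha+\beta$ and $y=\sin(\alpha-\beta)$. Since $pp'/4=1/\sin^2\theta$, the minimum over the moduli is $|w|\sqrt J/\sin\theta$, where
$$
J=(1-k\cos2\alpha)(1+k\cos2\beta)=\sin^2\theta\cos^2\omega+(\sin\omega+ky)^2 .
$$
The minimum of $J$ over $y\in[-1,1]$ is $\sin^2\theta\cos^2\omega$ if $|\sin\omega|\le k$, and $(1-k|\sin\omega|)^2$ otherwise. By \eqref{f:support}, the minimum of the sum is $h(w)$.
\end{proof}

\begin{theorem}\label{t:arb}
Let $1<p<2$, and let $m$ be a bounded sequence. The following hold:
\begin{enumerate}
\item[(i)] $[m]_p\le\opn{m(\cL)}{L^p(\gamma_n)}$ for every $n$;
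\item[(ii)] if $p<q<p'$, then $\opn{m(\cL)}{L^q(\gamma_n)}\le C_{p,q}\,[m]_p$, with $C_{p,q}$ independent of $n$.
\end{enumerate}
Consequently $m(\cL)$ is bounded on $L^q(\gamma_n)$ for all $q\in(p,p')$ if and only if $[m]_q<\infty$ for all $q\in(p,2)$.
\end{theorem}

\begin{proof}
In (i) we may take $n=1$. By Lemma~\ref{l:borel}, the integral
$$
e^{i\omega}\int_0^\infty F(\rho e^{i\omega})\exp(-\zeta\rho e^{i\omega})\dd\rho
$$
converges in the half-plane $\Re(\zeta e^{i\omega})>h(e^{i\omega})$. There its modulus is at most $B/(\Re(\zeta e^{i\omega})-h(e^{i\omega}))$. For $\Re(\zeta e^{i\omega})>1$ it equals $\widehat m(\zeta)$. These half-planes cover $\C\setminus E_p$, and the integrals agree on their intersections. Since $E_p$ is convex, the maximum over $\omega$ of the denominator is $\dist(\zeta,E_p)$. This proves (i).

In (ii) we may assume, by duality and interpolation, that $q<2$. Choose $\theta_p<\theta'<\theta''<\theta_q$ and a small $\epsilon>0$. For $0<\rho\le\epsilon$, let $\Gamma_\rho$ be the path from $\epsilon e^{-i\theta'}$ to $\epsilon e^{i\theta'}$ that consists of the segments $\{re^{\pm i\theta'}:\rho\le r\le\epsilon\}$ and the arc $\{|t|=\rho,\ |\arg t|\ge\theta'\}$.

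The lens $E_p$ lies in $\{1-w:|\arg w|\le\theta_p\}$ and is symmetric about the origin. Hence $\dist(\pm e^{-t},E_p)\ge c|t|$ on $\Gamma_\rho$. The entire functions
$$
m_\pm(\lambda)=\frac{\pm1}{2\pi i}\int_{\Gamma_\rho}\widehat m(\pm e^{-t})\,e^{-t(\lambda+1)}\dd t
$$
do not depend on $\rho$. Taking $\rho=\min(\epsilon,1/|\lambda|)$, we see that $|m_\pm(\lambda)|\le C[m]_p$ for $|\arg\lambda|\le\pi/2-\theta''$. By (B), $m_\pm(\cL)$ has norm at most $C[m]_p$ on $L^q(\gamma_n)$.

For small $\epsilon$, the four points $\pm\exp(-\epsilon e^{\pm i\theta'})$ lie in the interior of $E_q\setminus E_p$. Join them in pairs by two arcs in this set, so that together with the paths $\pm\exp(-\Gamma_\epsilon)$ they form a positively oriented loop around $E_p$. Call the union of the two arcs $\Gamma$. It depends only on $p$ and $q$. Since $m(j)=(2\pi i)^{-1}\oint\widehat m(\zeta)\zeta^j\dd\zeta$,
$$
m(\cL)=m_+(\cL)+(-1)^{\cL}m_-(\cL)+\frac1{2\pi i}\int_\Gamma\widehat m(\zeta)\,\zeta^{\cL}\dd\zeta .
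$$
The operator $(-1)^\cL$ is the reflection in the origin. By (A), the last term has norm at most $C[m]_p$ on $L^q(\gamma_n)$. This proves (ii). The final assertion follows from (i) and (ii).
\end{proof}

\begin{corollary}
If $1<p<q<p'$, then for every bounded sequence $m$
$$
\sup_n\,\opn{m(\cL)}{L^q(\gamma_n)}\le C_{p,q}\,\opn{m(\cL)}{L^p(\gamma_1)}.
$$
\end{corollary}

\begin{proof}
Combine the two parts of Theorem~\ref{t:arb}.
\end{proof}

\subsection{Spectral projections}

We end with a description of the bounded spectral projections of $\cL$.

\begin{corollary}
Let $J\subset\{0,1,2,\dots\}$ and $p\in(1,\infty)\setminus\{2\}$. Then $\sum_{j\in J}\cP_j$ is bounded on $L^p(\gamma_n)$ if and only if $J$ differs by a finite set from the empty set, the even numbers, the odd numbers or the whole spectrum.
\end{corollary}

\begin{proof}
Let $m=\One_J$ and $p<2$. If $m(\cL)$ is bounded, then by Theorem~\ref{t:arb} the function $\widehat m$ continues across the unit circle, except possibly at $\pm1$. Szeg\H{o}'s theorem \cite[Ch.~11]{Re} states that a power series with finitely many distinct coefficients that continues across an arc of the unit circle has eventually periodic coefficients. So $\widehat m$ is rational, and its nonzero poles are simple and lie in $\{\pm1\}$. Hence $m(j)=a+(-1)^jb$ for all large $j$. Conversely, such a sequence has $[m]_q<\infty$ for every $q\in(1,2)$, and Theorem~\ref{t:arb} applies.
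\end{proof}

\begin{thebibliography}{GMMST}

\bibitem[Bo]{Bo} R.P. Boas, \emph{Entire Functions}, Academic Press, New York, 1954.

\bibitem[Br]{Br} T. Bruno, Endpoint results for the Riesz transform of the Ornstein--Uhlenbeck operator, \emph{J. Fourier Anal. Appl.} \textbf{25} (2019), 1609--1631.

\bibitem[CD]{CD} A. Carbonaro and O. Dragi\v{c}evi\'c, Functional calculus for generators of symmetric contraction semigroups, \emph{Duke Math. J.} \textbf{166} (2017), 937--974.

\bibitem[CMM]{CMM} A. Carbonaro, G. Mauceri and S. Meda, Comparison of spaces of Hardy type for the Ornstein--Uhlenbeck operator, \emph{Potential Anal.} \textbf{33} (2010), 85--105.

\bibitem[CMW]{CMW} D. Celotto, S. Meda and B. Wr\'obel, $L^p$ spherical multipliers on homogeneous trees, \emph{Studia Math.} \textbf{247} (2019), 175--190.

\bibitem[E]{E} J.B. Epperson, The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel, \emph{J. Funct. Anal.} \textbf{87} (1989), 1--30.

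\bibitem[GMMST]{GMMST} J. Garc\'{\i}a-Cuerva, G. Mauceri, S. Meda, P. Sj\"ogren and J.L. Torrea, Functional calculus for the Ornstein--Uhlenbeck operator, \emph{J. Funct. Anal.} \textbf{183} (2001), 413--450.

\bibitem[GM]{GM} C.E. Guti\'errez and J. Manfredi, A direct obstacle proof of a dimension-free weak-type $(1,1)$ bound for the Gaussian Riesz transforms, {\tt arXiv:2610.26478}.

\bibitem[HMM]{HMM} W. Hebisch, G. Mauceri and S. Meda, Holomorphy of spectral multipliers of the Ornstein--Uhlenbeck operator, \emph{J. Funct. Anal.} \textbf{210} (2004), 101--124.

\bibitem[MM]{MM} G. Mauceri and S. Meda, $BMO$ and $H^1$ for the Ornstein--Uhlenbeck operator, \emph{J. Funct. Anal.} \textbf{252} (2007), 278--313.

\bibitem[MMS]{MMS} G. Mauceri, S. Meda and P. Sj\"ogren, Sharp estimates for the Ornstein--Uhlenbeck operator, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) \textbf{3} (2004), 447--480.

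\bibitem[Me]{Me} P.A. Meyer, \emph{Transformations de Riesz pour les lois gaussiennes}, Springer Lecture Notes in Mathematics \textbf{1059} (1984), 179--193.

\bibitem[RS]{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics I: Functional Analysis}, Academic Press, New York, 1980.

\bibitem[Re]{Re} R. Remmert, \emph{Classical Topics in Complex Function Theory}, Springer, New York, 1998.

\bibitem[St]{St} E.M. Stein, \emph{Topics in Harmonic Analysis Related to the Littlewood--Paley Theory}, Annals of Math. Studies \textbf{63}, Princeton, 1970.

\bibitem[W]{W} F.B. Weissler, Two-point inequalities, the Hermite semigroup, and the Gauss--Weierstrass semigroup, \emph{J. Funct. Anal.} \textbf{32} (1979), 102--121.

\end{thebibliography}
\end{document}
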